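\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,bm,enumitem,hyperref}
\setlist[enumerate]{label=\upshape(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F_q}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ba}{{\bm a}}
\newcommand{\bb}{{\bm b}}
\newcommand{\be}{{\bm e}}
\newcommand{\bh}{{\bm h}}
\newcommand{\bz}{{\bm z}}
\newcommand{\su}{{\mathfrak u}}
\newcommand{\sv}{{\mathfrak v}}
\newcommand{\ee}{\mathrm e}

\begin{document}

\title[Discrepancy below the Halton order]{Nets of Random Rank-1 Lattices with Discrepancy below the Halton Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
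In every dimension $d\ge3$ we show that there are $n$-point sets with star
discrepancy $o(n^{-1}(\log n)^{d-1})$. The order $n^{-1}(\log n)^{d-1}$ goes
back to 1960 and was widely conjectured to be optimal. In dimension three we
save a power of the logarithm and reach
$n^{-1}(\log n)^{21/11}(\log\log n)^2$. The point sets are digital nets in a
large prime base. Locally they are rank-1 lattices and their duals, and these
lattices can be drawn at random almost independently. For $d\ge4$ a different
randomization saves the factor $(\log\log n)^{d/2-1}$. The same savings hold
for infinite sequences in dimension $d-1$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the best possible convergence rate of
quasi-Monte Carlo (QMC) rules. For a set $\bm X$ of $n$ points in $[0,1)^d$ we put
\[
 D(\bm X)\coloneqq\sup_{\bm t\in[0,1]^d}
 \big|\,|\bm X\cap[\bm0,\bm t)|-n\,t_1\cdots t_d\,\big|
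 \quad\text{and}\quad
 D(n,d)\coloneqq\inf_{|\bm X|=n}D(\bm X).
\]
The ratio $D(\bm X)/n$ is the \emph{star discrepancy}. It is the worst-case
error of the equal-weight rule with nodes $\bm X$ for functions of
Hardy--Krause variation at most one, see e.g.\ \cite{Nie92}.

Two classical families of point sets have small discrepancy.
\begin{enumerate}
\item Rank-1 lattices $\{\frac kn\bz\bmod1\}_{k=0}^{n-1}$ with a suitable
generating vector $\bz$ satisfy
$D(\bm X)\lesssim(\log n)^{d-1}\log\log n$, see \cite{Byk12,DKP22}.
\item The digit constructions of Hammersley and Halton \cite{Hal60},
Sobol' \cite{Sob67}, Faure \cite{Fau82} and Niederreiter \cite{Nie92} give
\begin{equation}\label{eq:halton}
 D(n,d)\lesssim(\log n)^{d-1}.
\end{equation}
\end{enumerate}
For $d=2$ the bound \eqref{eq:halton} is sharp \cite{Sch72}. For $d\ge3$, Roth's
lower bound $(\log n)^{(d-1)/2}$ from \cite{Rot54} was improved by a small
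power of $\log n$ in \cite{BL08,BLV08}. Closing the gap is the ``great open
problem'' of \cite{BC87}. The classical conjecture says that
\eqref{eq:halton} is sharp in every dimension, cf.\ \cite[Chapter~3]{Nie92}.
It is supported by Levin's matching lower bounds for the Halton sequence and
for large classes of digital constructions \cite{Lev16}. A competing
conjecture predicts the exponent $d/2$, cf.\ \cite{BL08,Skr16}. It comes from
the small ball problem, whose probabilistic version was recently solved in
\cite{BNU26}. To our knowledge, the order in \eqref{eq:halton} has not been
improved in any dimension.

Our starting point is the work of Bartel, Gilbert, Kuo and Sloan
\cite{BGKS25}. For function approximation, a full rank-1 lattice loses half of
the convergence rate \cite{BKUV17}, and they recover the rate by adding
randomness while keeping the algebraic structure. We pursue the same
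principle for integration, where the open question is the power of the
logarithm. In Theorems~\ref{thm:three} and~\ref{thm:high} we prove
\begin{align*}
 D(n,3)&\lesssim(\log n)^{21/11}(\log\log n)^2,\\
 D(n,d)&\lesssim\frac{(\log n)^{d-1}}{(\log\log n)^{d/2-1}}
 \qquad\text{for }d\ge4.
\end{align*}
Hence the classical conjecture is false in every dimension $d\ge3$. By
Corollary~\ref{cor:seq}, its version for infinite sequences is false in every
dimension $d\ge2$.

The idea is as follows. For a digital net with $n=q^m$ points in a prime
base~$q$, the error for a box is a sum of about $m^{d-1}$ errors of lattices
modulo $q$. If each of them has size $(\log q)^{d-1}$, then adding absolute
values gives back \eqref{eq:halton}. We make these errors cancel, for all
boxes at once. For $d=3$ the lattices are governed by about $m^2/2$ free
parameters, namely the coordinates of Fock and Goncharov \cite{FG06} for a
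triple of flags. A box has only $3m$ digits, so a union bound over all boxes
is affordable. For $d\ge4$ the randomness comes from digit permutations, as
in scrambled nets \cite{Owe95}.

Section~\ref{sec:nets} contains the decomposition of a net into lattices. In
Section~\ref{sec:lattices} we study one random rank-1 lattice that is
conditioned to have no short dual vector. Section~\ref{sec:three} assembles
such lattices into a three-dimensional net. Higher dimensions are treated in
Section~\ref{sec:high}, which does not rely on Sections~\ref{sec:lattices}
and~\ref{sec:three} except in its final corollary. Open questions are collected in
Section~\ref{sec:conclusion}.

\medskip
\paragraph{Notation.}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$.
Multi-indices $\ba,\bb$ lie in $\mathbb N_0^d$, $|\ba|$ is the sum of the
entries, and $\be_i$ are the unit vectors. We put
$\ee(t)=\exp(2\pi\mathrm it)$, and $\|t\|$ is the distance from $t\in\mathbb R$ to
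$\mathbb Z$. For a subspace $C\subseteq\F^d$, the orthogonal space $C^\perp$ is
taken with respect to the standard bilinear form.

\section{Digital nets as unions of lattices}\label{sec:nets}

Let $q$ be a prime, $m\ge d$, and $V$ a vector space of dimension $m$
over $\F$. For $1\le i\le d$ and $1\le j\le m$, let $\phi_{i,j}$ be a linear
form on $V$ and $\pi_{i,j}\colon\F\to\{0,\dots,q-1\}$ a bijection. We call
\[
 \bm X=\Big\{\Big(\sum_{j=1}^m\pi_{i,j}(\phi_{i,j}(k))\,q^{-j}\Big)_{i=1}^d\Big\}_{k\in V}
\]
a \emph{net} if the forms $\phi_{i,j}$ with $j\le b_i$ are linearly independent
whenever $|\bb|=m$. Then every elementary box
$\prod_i[c_iq^{-b_i},(c_i+1)q^{-b_i})$ of shape $\bb$ contains exactly one
point, i.e., $\bm X$ is a $(0,m,d)$-net.

For $\bm y=(y_{i,j})\in\F^{d\times m}$ and $|\ba|\le m$ let
\[
 K_\ba\coloneqq\{k\in V:\phi_{i,j}(k)=y_{i,j}\text{ for all }i\text{ and }j\le a_i\}.
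\]
If $|\ba|=m-s$ with $1\le s\le d-1$, we define the \emph{cell}
\[
 Y_\ba\coloneqq\{(\phi_{i,a_i+1}(k))_{i=1}^d:k\in K_\ba\}\subseteq\F^d.
\]
It is a coset of an $s$-dimensional subspace $C_\ba$, and any $s$ coordinates
are linearly independent on $C_\ba$. For digits
$\bm x=(x_{i,j})\in\{0,\dots,q-1\}^{d\times m}$ we put
$A_{i,j}\coloneqq\pi_{i,j}^{-1}(\{0,\dots,x_{i,j}-1\})$ and
\begin{equation}\label{eq:Ea}
 E_\ba(\bm x,\bm y)\coloneqq\Big|Y_\ba\cap\prod_iA_{i,a_i+1}\Big|
 -q^{s-d}\prod_ix_{i,a_i+1}.
\end{equation}
The following decomposition underlies the usual discrepancy bounds for nets,
cf.\ \cite[Chapter~4]{Nie92}. What matters here is that the remainder does
not depend on~$q$.

\begin{lemma}\label{lem:cells}
Every net satisfies, with $y_{i,j}=\pi_{i,j}^{-1}(x_{i,j})$,
\[
 D(\bm X)\le d+(m+1)^{d-1}
 +\max_{\bm x}\Big|\sum_{m-d<|\ba|<m}E_\ba(\bm x,\bm y)\Big|.
\]
\end{lemma}

\begin{proof}
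Every elementary slab of width $q^{-m}$ contains one point. At a cost of at
most $d$ we may therefore assume $t_i=\sum_{j\le m}x_{i,j}q^{-j}$. For
$0\le a<m$ let $I_{i,a}$ consist of the numbers that share their first $a$
digits with $t_i$ and have a smaller digit in position $a+1$. The boxes
$\prod_iI_{i,a_i}$ partition $[\bm0,\bm t)$, and we consider their errors.

For $|\ba|\le m-d$ the box is a union of elementary boxes of volume $q^{-m}$,
so its error is zero. For $m-d<|\ba|<m$ its error is \eqref{eq:Ea}. To each
$\ba$ with $|\ba|\ge m$ assign some $\bb\le\ba$ with $|\bb|=m$. The boxes
assigned to $\bb$ are disjoint subsets of the elementary box of shape $\bb$
that contains $\bm t$, so their total error lies in $[-1,1]$. There are at
most $(m+1)^{d-1}$ shapes $\bb$.
\end{proof}

\begin{lemma}\label{lem:alln}
If $\bm X$ is a net and $n\le q^m$, then $D(n,d)\le D(\bm X)$. If the points
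are ordered by their first coordinate and this coordinate is deleted, then
every initial segment $\bm X'$ satisfies $D(\bm X')\le D(\bm X)$.
\end{lemma}

\begin{proof}
The first $n$ points are exactly those with first coordinate below
$nq^{-m}$. Stretch this coordinate by the factor $q^m/n$, or delete it.
\end{proof}

\section{Rank-1 lattices without short dual vectors}\label{sec:lattices}

In this section and the next, $d=3$, the number $Q$ is sufficiently large,
$q\in(Q,2Q]$ is a prime, and
\[
 \ell\coloneqq\log Q,\qquad B\coloneqq\ell^5.
\]
Frequencies in $\F$ are represented by integers of modulus less than $q/2$. Let
$\mathcal Z\coloneqq(\F\setminus\{0\})^3$. For $\bz\in\mathcal Z$ we put
\[
 C_1(\bz)\coloneqq\F\,\bz\qquad\text{and}\qquad C_2(\bz)\coloneqq C_1(\bz)^\perp.
\]
After division by $q$, the first set is the rank-1 lattice with generating
vector $\bz$. A \emph{box} $I=I_1\times I_2\times I_3\subseteq\F^3$ is a product
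of cyclic intervals. With $\hat I_i(h)=\frac1q\sum_{y\in I_i}\ee(-hy/q)$ and
$\hat I(\bh)=\prod_i\hat I_i(h_i)$, the character property gives for
$s\in\{1,2\}$
\[
 \mathcal E_s(\bz,I)\coloneqq|C_s(\bz)\cap I|-q^{s-3}|I|
 =q^s\sum_{\bh\in C_s(\bz)^\perp\setminus\{\bm0\}}\hat I(\bh).
\]
Let $\bar h$ be the largest power of two not exceeding $\max\{1,|h|\}$, and
let $r(\bh)\coloneqq\bar h_1\bar h_2\bar h_3$. Then $|\hat I(\bh)|\le1/r(\bh)$.
The \emph{class} of $\bh$ is the triple $(\bar h_1,\bar h_2,\bar h_3)$. There are
$\lesssim\ell^3$ classes, and the class of $\bh$ has $\lesssim r(\bh)$ elements.

\begin{definition}
A vector $\bh\ne\bm0$ is \emph{$s$-short} if $r(\bh)\le q^s/B$. The vector
$\bz$ is \emph{$s$-bad} if $C_s(\bz)^\perp$ contains an $s$-short vector.
\end{definition}

Let $\mathcal Z_s$ be the set of $\bh\in\mathcal Z$ for which $\bh/\gcd(\bh)$ is
not $s$-short, and put
\[
 F_s(\bz,I)\coloneqq q^s\!\!\sum_{\bh\in\mathcal Z_s\cap C_s(\bz)^\perp}\!\!\hat I(\bh),
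 \qquad
 R_s(\bz)\coloneqq q^s\!\!\sum_{\bh\in\mathcal Z_s\cap C_s(\bz)^\perp}\frac1{r(\bh)}.
\]
The number $F_s$ is real and $|F_s|\le R_s$.

Expectations in this section refer to a uniformly distributed
$\bz\in\mathcal Z$. All quantities depend only on the ratios of the entries
of $\bz$, so one entry may also be kept fixed. A given $\bh\ne\bm0$ lies in
$C_s(\bz)^\perp$ with probability at most $2q^{-s}$, and this probability is
the same for all $\bh\in\mathcal Z$. There are $\lesssim\ell^2q^s/B$ vectors that
are $s$-short. Consequently
\begin{equation}\label{eq:first}
 \Prob(\bz\text{ is $s$-bad})\lesssim\ell^2/B
 \qquad\text{and}\qquad \E R_s\lesssim\ell^3.
\end{equation}

\begin{lemma}\label{lem:good}
There is a function $G\ge0$ on $\mathcal Z$ with $\E G\lesssim\ell\log\ell$ such
that, whenever $\bz$ is not $s$-bad,
\[
 R_s(\bz)\lesssim\ell^8\qquad\text{and}\qquad
 |\mathcal E_s(\bz,I)-F_s(\bz,I)|\le G(\bz)\quad\text{for all boxes }I.
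\]
\end{lemma}

\begin{proof}
A class $\bm H$ that meets $\mathcal Z_s$ has product $P>q^s/B$. Choose powers
of two $L_i\le H_i$ with $q^s/(2B)<L_1L_2L_3\le q^s/B$, and cover the class by
$\lesssim PB/q^s$ blocks of $L_1\times L_2\times L_3$ consecutive integers. Each
block contains at most one vector of $C_s(\bz)^\perp$, since the difference of
two would be $s$-short. So each class contributes $\lesssim B$ to $R_s$, and
$R_s\lesssim B\ell^3$.

As $\bz$ is not $s$-bad, all vectors of $\mathcal Z\cap C_s(\bz)^\perp$ lie in
$\mathcal Z_s$. Hence $\mathcal E_2=F_2$, and $\mathcal E_1-F_1$ is the
contribution of the vectors with exactly one zero entry. Those with $h_3=0$
contribute $|I_3|/q$ times the error of the planar lattice $\F(z_1,z_2)$ for
$I_1\times I_2$. Let $g=\pm z_2/z_1$ with $0<g<q/2$. It is classical that this
error is $\lesssim\sum_jc_j$, where $g/q=[0;c_1,c_2,\dots]$, see
\cite[Chapter~5]{Nie92} or \cite[Section~2]{NP26}. The convergent preceding
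$c_j$ gives a solution of $uz_1+vz_2=0$ with $0<|u|,|v|<q/2$ and
$|uv|\le q/c_j$, and different $j$ give different solutions. Since $\bz$ is not
$1$-bad, $|uv|>q/B$. Thus we may take for $G$ a constant multiple of
\[
 \sum_{i<j}\ \sum_{\substack{uz_i+vz_j=0\\ q/B<|uv|\le q}}\frac q{|uv|}.
\]
Each pair $(u,v)$ occurs with probability $1/(q-1)$, so
$\E G\lesssim\ell\log B$.
\end{proof}

The next lemma is the source of cancellation. Its bound does not grow
with $q$.

\begin{lemma}\label{lem:mean}
For every box $I$ we have $|\E F_s(\bz,I)|\lesssim1$.
\end{lemma}

\begin{proof}
We have to bound the sum of $\hat I$ over $\mathcal Z_s$. The sum over
$\mathcal Z$ equals $\prod_i(\bm1_{I_i}(0)-|I_i|/q)$, which has modulus at most
one. Writing each vector as $t$ times a primitive one and using the M\"obius
function $\mu$, the sum over $\mathcal Z\setminus\mathcal Z_s$ becomes
\begin{equation}\label{eq:moebius}
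 \sum_{t,v\ge1}\mu(v)\sum_{H_1H_2H_3\le q^s/B}\ \prod_{i=1}^3\tau_i(H_i),
 \qquad
 \tau_i(H)\coloneqq\sum_{\substack{g\ne0,\ \overline{vg}=H\\|tvg|<q/2}}\hat I_i(tvg),
\end{equation}
where the $H_i$ are powers of two. Summing a geometric series, we find real
numbers $\theta,\theta'$ depending on $I_i$ with
\[
 \hat I_i(h)+\hat I_i(-h)=\frac{\sin(2\pi h\theta')-\sin(2\pi h\theta)}{q\sin(\pi h/q)}.
\]
So $\tau_i(H)$ is a difference of two sums $\sum_gc(g)\sin(2\pi g\vartheta)$.
Here $g$ runs through consecutive integers in $[H/v,2H/v)$, the number
$\vartheta$ does not depend on $H$, and $c$ is decreasing with
$0<c(g)\le1/(2tvg)$. The inequality
$|\sin(2\pi g\vartheta)|\le2\pi g\|\vartheta\|$ and summation by parts bound such
a sum by a constant times
\[
 \frac1{tv}\min\Big\{\frac{H\|\vartheta\|}v,\frac v{H\|\vartheta\|}\Big\}.
\]
Hence $\sum_H|\tau_i(H)|\lesssim1/(tv)$, and \eqref{eq:moebius} has modulus
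$\lesssim\sum_{t,v}(tv)^{-3}\lesssim1$.
\end{proof}

Discarding the bad vectors $\bz$ changes the mean of $F_s$. To control this
change we count pairs of frequencies, on average over the prime $q$.

\begin{lemma}\label{lem:count}
Let $\bm H,\bm H'$ be classes with products $P,P'$. Let $T_q(\bm H,\bm H')$ be
the number of pairs $\bh,\bh'\in\mathcal Z$ from these classes that are
proportional modulo $q$ but not over $\mathbb Q$. Then the average of
$T_q(\bm H,\bm H')$ over the primes $q\in(Q,2Q]$ is
\[
 \lesssim\ell\,\frac{PP'}{Q^2}+\ell\sqrt{\frac{PP'}Q}
 +\ell^2\sqrt{PP'}\,\max_i\frac{\sqrt{H_iH_i'}}Q.
\]
\end{lemma}

\begin{proof}
Write $(h_i,h_i')=t_i\eta_i$ with $t_i\ge1$ and $\eta_i\in\mathbb Z^2$ primitive.
For given $t_i$, the vector $\eta_i$ has nonzero entries and lies in a centred
rectangle of area $16H_iH_i'/t_i^2$. So there are $\lesssim H_iH_i'/t_i^2$ choices
for it. The prime $q$ divides all $\det(\eta_i,\eta_j)$, and the three vectors
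$\eta_i$ are not all parallel. A nonzero determinant has modulus less than
$2Q^2$ and thus at most two prime factors above $Q$. It is therefore divisible
by a proportion $\lesssim\ell/Q$ of the primes in $(Q,2Q]$.

Suppose first that two of the vectors are parallel, say $\eta_1=\pm\eta_2$.
The number of choices of $t_1,t_2,\eta_1,\eta_2$ is
\[
 \lesssim\sum_{t_1\le Q}\sum_{t_2\ge1}
 \min\Big\{\frac{H_1H_1'}{t_1^2},\frac{H_2H_2'}{t_2^2}\Big\}
 \lesssim\ell\sqrt{H_1H_1'H_2H_2'}.
\]
There are $\lesssim H_3H_3'$ choices for $(h_3,h_3')$, and the condition
$q\mid\det(\eta_1,\eta_3)$ gives the factor $\ell/Q$. This yields the third
term.

Now suppose that no two are parallel. Fix $t_1,t_2,t_3$, put
$S_i=H_iH_i'/Q$ and $S_i'=S_i/t_i^2$, and relabel so that $S_3'$ is the largest.
On average there are $\lesssim\ell QS_1'S_2'$ choices of $\eta_1,\eta_2$. The
vector $\eta_3$ lies in the lattice $\{\eta:q\mid\det(\eta_1,\eta)\}$ of
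determinant $q$. A centred rectangle of area $S$ contains at most $1+S/q$
pairwise non-parallel vectors of this lattice. Indeed, after ordering them by
angle in a half-plane, consecutive vectors span non-overlapping triangles of
area at least $q/2$. So there are $\lesssim1+S_3'$ choices of $\eta_3$.

The terms with $S_3'\ge1$ sum to $\lesssim\ell QS_1S_2S_3$, which is the first
term. In the other terms all $S_i'$ are less than one, and
$S_1'S_2'\le(S_1'S_2'S_3')^{2/3}$. Since
$\sum_{t>\sqrt S}(S/t^2)^{2/3}\lesssim\sqrt S$ for all $S>0$, they sum to
$\lesssim\ell Q\sqrt{S_1S_2S_3}$, which is the second term.
\end{proof}

\begin{lemma}\label{lem:prime}
There is a prime $q\in(Q,2Q]$ such that
\[
 \E\big[R_s(\bz)\,\bm1_{\{\bz\text{ is $s$-bad}\}}\big]\lesssim\ell(\log\ell)^2
 \qquad\text{for }s=1,2.
\]
\end{lemma}

\begin{proof}
Every class $\bm H'$ that meets $\mathcal Z_s$ has product $P'>q^s/B$ and
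contributes $\lesssim1$ to $\E R_s$. Among these classes, only
$\lesssim\ell(\log\ell)^2$ satisfy both $P'\le\ell^{14}q^s/B$ and
$\max_iH_i'\ge q/\ell^{14}$. They need no further attention. The other classes
satisfy
\begin{equation}\label{eq:regular}
 P'>\frac{Q^s}B\qquad\text{and}\qquad
 \frac{Q^s}{BP'}\cdot\frac{\max_iH_i'}Q\le2\ell^{-14}.
\end{equation}

If $\bz$ is $s$-bad, then $C_s(\bz)^\perp$ contains a primitive $s$-short vector
$\bh$. By the definition of $\mathcal Z_s$, no $\bh'\in\mathcal Z_s$ is
proportional to $\bh$ over $\mathbb Q$. We sum over all such pairs
$(\bh,\bh')$.

Consider the pairs that are not proportional modulo $q$. Both vectors lie in
$C_s(\bz)^\perp$ with probability $0$ for $s=2$ and at most $(q-1)^{-2}$ for
$s=1$. These pairs contribute $\lesssim\ell^5/B=1$.

The remaining pairs contribute $\lesssim\sum T_q(\bm H,\bm H')/P'$. The sum
runs over the classes $\bm H$ with $P\le4Q^s/B$ and the classes $\bm H'$ with
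\eqref{eq:regular}, where all entries are at most $Q$. This range does not
depend on $q$. We have $\sum_{\bm H}P\lesssim\ell^2Q^s/B$ and
$\sum_{\bm H}\sqrt P\lesssim\ell^2\sqrt{Q^s/B}$. So the three terms in
Lemma~\ref{lem:count} bound the average of the sum over $q$ by a constant times
\[
 \ell^6/B+\ell^7Q^{-1/2}+\ell^2\cdot\ell^2\cdot\ell^3\cdot\ell^{-7}\lesssim\ell.
\]
We add the sums for $s=1$ and $s=2$ and choose a prime $q$ for which the total
is at most its average.
\end{proof}

\section{The discrepancy bound in three dimensions}\label{sec:three}

We fix the prime $q$ from Lemma~\ref{lem:prime}, take $V=\F^m$, and let all
$\pi_{i,j}$ be the standard identification of $\F$ with $\{0,\dots,q-1\}$. For
$|\bb|=m$ let $\Delta_\bb$ be the determinant with the rows
\[
 \phi_{1,1},\dots,\phi_{1,b_1},\ \phi_{2,1},\dots,\phi_{2,b_2},\
 \phi_{3,1},\dots,\phi_{3,b_3}.
\]
We have a net if and only if no $\Delta_\bb$ vanishes. The following fact is
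known from \cite[Section~9]{FG06}; we include its short proof.

\begin{lemma}\label{lem:FG}
Every array $(\Delta_\bb)_{|\bb|=m}$ of nonzero elements of $\F$ is the array of
determinants of a net.
\end{lemma}

\begin{proof}
Choose $\phi_{1,1},\dots,\phi_{1,m}$ with determinant $\Delta_{(m,0,0)}$. For
$j=1,\dots,m$ choose $\phi_{2,j}$ to produce $\Delta_{(m-j,j,0)}$. Then, for
$j=1,\dots,m$, choose $\phi_{3,j}$ to produce all $\Delta_\bb$ with $b_3=j$. In
each step the determinants to be prescribed are linear functions of the new
row. Substitute $\phi_{1,b_1+1}$ for this row. Then the function with index
$\bb$ becomes, up to sign, a determinant prescribed earlier, while the
functions with a larger first index vanish. So the functions are linearly
independent and can take any values.
\end{proof}

To a cell with $|\ba|=m-s$ we attach the vector
\[
 \bz_\ba\coloneqq\begin{cases}
 (\Delta_{\ba+\be_1},\Delta_{\ba+\be_2},\Delta_{\ba+\be_3})&\text{if }s=1,\\
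 (\Delta_{\ba+\be_2+\be_3},\Delta_{\ba+\be_1+\be_3},\Delta_{\ba+\be_1+\be_2})&\text{if }s=2.
 \end{cases}
\]
Its three indices form a triangle in the grid $\{|\bb|=m\}$, which we identify
with $\ba$. Two different triangles with a common edge have different values
of $s$. Let $S_\ba$ be the set of the indices of the second and third entries.
Both have first coordinate $a_1+s-1$.

\begin{lemma}\label{lem:causal}
For $\sigma\in\F^{5m}$ there are boxes $I_\ba(\sigma,\Delta)$ with the following
properties.
\begin{enumerate}
\item The box $I_\ba$ depends only on $\sigma$ and on the $\Delta_\bb$ with
$b_1\ge a_1+s$.
\item For every net with determinants $\Delta$ and every $\bm x$ there is a
$\sigma$ such that
$E_\ba(\bm x,\bm x)=\mathcal E_s(\bz_\ba,I_\ba(\sigma,\Delta))$ for all cells $\ba$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof every sign $\pm$ depends only on the indices involved. For
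$|\ba|=m-1$ let $v_\ba\in V$ be the vector of cofactors of the $m-1$ forms that
define $K_\ba$. It spans the direction of $K_\ba$, and
$\phi_{i,a_i+1}(v_\ba)=\pm\Delta_{\ba+\be_i}$. So $C_\ba$ equals $C_1(\bz_\ba)$ up
to sign changes of the coordinates. For $|\ba|=m-2$ and
$\bz_\ba=(z_1,z_2,z_3)$, the vectors $v_{\ba+\be_1}$ and $v_{\ba+\be_2}$ show that
$C_\ba$ is spanned by $(0,\pm z_3,\pm z_2)$ and $(\pm z_3,0,\pm z_1)$. So $C_\ba$
equals $C_2(\bz_\ba)$ up to sign changes.

Take $\bm y=\bm x$. For $|\bb|=m$ and $b_1\ge1$ let $k_\bb$ be the only element
of $K_\bb$, and put
\[
 \rho_{\bb,i}\coloneqq\phi_{i,b_i+1}(k_\bb)-x_{i,b_i+1}\qquad(i=2,3).
\]
Since $k_{\ba+s\be_1}\in K_\ba$, the shifted cell $Y_\ba-(x_{i,a_i+1})_i$ contains
the point
\begin{equation}\label{eq:known}
 (0,\rho_{\ba+s\be_1,2},\rho_{\ba+s\be_1,3}).
\end{equation}
For $s=1$ and $a_1\ge1$ we move from this point along the line until the
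second or the third coordinate vanishes. This gives
\[
 \rho_{\ba+\be_2,3}=\rho_{\ba+\be_1,3}\pm\frac{\Delta_{\ba+\be_3}}{\Delta_{\ba+\be_2}}\rho_{\ba+\be_1,2},
 \qquad
 \rho_{\ba+\be_3,2}=\rho_{\ba+\be_1,2}\pm\frac{\Delta_{\ba+\be_2}}{\Delta_{\ba+\be_3}}\rho_{\ba+\be_1,3}.
\]
These recursions lower the first index by one. They determine every $\rho$
except the $2m$ values $\rho_{\bb,3}$ with $b_2=0$ and $\rho_{\bb,2}$ with
$b_3=0$. Let $\sigma$ consist of these values and the $3m$ digits $\bm x$. For
arbitrary $\sigma$ we define $\rho$ by the same recursions. Then
$\rho_{\bb,i}$ depends only on $\sigma$ and on the $\Delta_{\bb'}$ with
$b_1'\ge b_1$.

Finally, subtract the point \eqref{eq:known} from
$\prod_i\{-x_{i,a_i+1},\dots,-1\}$ and apply the sign changes. The result is the
required box $I_\ba$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:three}
For all $n\ge16$ we have $D(n,3)\lesssim(\log n)^{21/11}(\log\log n)^2$.
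\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $\ell=(\log n)^{1/11}$, $Q=\exp(\ell)$ and
$m=\lceil\ell^{10}\rceil$, so that $q^m\ge n$. By Lemma~\ref{lem:alln} it is
enough to find a net with $D(\bm X)\lesssim\ell^{21}(\log\ell)^2$.

\smallskip\emph{Step 1: the random net.}
Under $\Prob$ let the $\Delta_\bb$ be independent and uniform in
$\F\setminus\{0\}$. Call the triangle $\ba$ bad if $\bz_\ba$ is $s$-bad. By
\eqref{eq:first} this has probability at most $p\lesssim\ell^{-3}$, and each
triangle meets at most $12$ others. By the Lov\'asz local lemma and its
standard proof \cite[Lemma~5.1.1]{AS16}, a triangle is bad with probability
at most $2p$ even when we condition on any set of other triangles not being
bad. In particular we can define $\Prob^*$ as $\Prob$ conditioned on no
triangle being bad.

Let $U_\ba$ be the set of vertices of the triangles that meet $S_\ba$, and let
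$N_\ba$ be the event that none of these triangles is bad. As in \cite{HSS11},
every $f\ge0$ that depends only on the entries in $U_\ba$ satisfies
\begin{equation}\label{eq:LLL}
 \E^*f\le2\,\E[f\,\bm1_{N_\ba}].
\end{equation}
To see this, let $O$ be the event that no triangle disjoint from $U_\ba$ is
bad. It is independent of $f\bm1_{N_\ba}$. Hence $\E^*f$ is at most
$\E[f\bm1_{N_\ba}]\,\Prob(O)/\Prob(\text{no triangle is bad})$. Only boundedly
many triangles meet $U_\ba$, so the last quotient is at most
$(1-2p)^{-C}\le2$.

\smallskip\emph{Step 2: the effect of the conditioning.}
We claim that
\begin{equation}\label{eq:collateral}
 \E[R_s(\bz_\ba)(1-\bm1_{N_\ba})]\lesssim\ell(\log\ell)^2.
\end{equation}
Lemma~\ref{lem:prime} covers the event that $\ba$ itself is bad. It remains to
consider, for boundedly many $\ba'\ne\ba$, the event that $\ba'$ is bad and
$\ba$ is not. We show that each contributes $\lesssim\ell^3\cdot\ell^2/B=1$.

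For $s=1$, some vertex of $\ba$ does not belong to $\ba'$. The average of
$R_1(\bz_\ba)$ over the entry at this vertex is $\lesssim\ell^3$, whatever the
other entries are. Now apply \eqref{eq:first} to $\ba'$.

For $s=2$ it suffices to show that $\ba'$ is bad with conditional probability
$\lesssim\ell^2/B$, given any $\bz_\ba$ that is not $2$-bad. If the triangles
share at most one vertex, this is \eqref{eq:first}. Otherwise they share two
vertices $\bb,\bb'$, and $|\ba'|=m-1$. A $1$-short vector with a nonzero entry
at the third vertex of $\ba'$ is orthogonal to $\bz_{\ba'}$ with probability at
most $1/(q-1)$, and there are $\lesssim\ell^2q/B$ such vectors. Any other
$1$-short vector orthogonal to $\bz_{\ba'}$ would give
$u\Delta_\bb+v\Delta_{\bb'}=0$ with $(u,v)\ne(0,0)$ and $\bar u\bar v\le q/B$.
Then some multiple of $\bz_\ba$ would have the entries $v$ and $-u$ and be
$2$-short, which we excluded. This proves \eqref{eq:collateral}.

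\smallskip\emph{Step 3: conditional means.}
Split the cells into boundedly many groups according to $s$ and to $\ba$
modulo $3$, and fix one group $\mathcal A$. No triangle meets two of the sets
$S_\ba$ with $\ba\in\mathcal A$. Let $\mathcal G$ be the $\sigma$-algebra generated by
all entries outside these sets. Under $\Prob^*$ and given $\mathcal G$, the pairs
$(\Delta_\bb)_{\bb\in S_\ba}$ with $\ba\in\mathcal A$ are independent, and each is
uniform subject to $N_\ba$. Let $\E_\ba$ denote the unrestricted average over
this pair. By Lemma~\ref{lem:mean},
\[
 \beta_\ba\coloneqq\max_I\big|\E^*[F_s(\bz_\ba,I)\mid\mathcal G]\big|
 \lesssim\frac{1+\E_\ba[R_s(\bz_\ba)(1-\bm1_{N_\ba})]}{\E_\ba\bm1_{N_\ba}}.
\]
The right-hand side depends only on the entries in $U_\ba\setminus S_\ba$. When
we apply \eqref{eq:LLL} to it, the denominator cancels. So
\eqref{eq:collateral}, \eqref{eq:first} and Lemma~\ref{lem:good} give
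\begin{equation}\label{eq:means}
 \E^*\beta_\ba\lesssim\ell(\log\ell)^2,\qquad
 \E^*R_s(\bz_\ba)\lesssim\ell^3,\qquad
 \E^*G(\bz_\ba)\lesssim\ell\log\ell.
\end{equation}

\smallskip\emph{Step 4: cancellation for all boxes.}
Condition on $\mathcal G$, fix $\sigma$, and reveal the pairs in order of
decreasing $a_1$. By Lemma~\ref{lem:causal}(i), the box $I_\ba(\sigma,\Delta)$ is
known before the pair of $\ba$ is revealed. Hence the terms
$F_s(\bz_\ba,I_\ba)$ become martingale differences after we subtract conditional
means of modulus at most $\beta_\ba$. By Lemma~\ref{lem:good} the differences
are bounded by some $M\lesssim\ell^8$. Their conditional variances sum to at
most the $\mathcal G$-measurable quantity
\[
 W\coloneqq M\sum_{\ba\in\mathcal A}\E^*[R_s(\bz_\ba)\mid\mathcal G],
 \qquad\text{where}\quad\E^*W\lesssim m^2\ell^{11}.
\]
By Freedman's inequality \cite{Fre75}, the martingale exceeds $t$ in modulus
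with probability at most $2\exp(-t^2/(2W+2Mt))$. The expected maximum over
the $q^{5m}$ values of $\sigma$ is thus $\lesssim\sqrt{Wm\ell}+Mm\ell$. Averaging
over $\mathcal G$ and using \eqref{eq:means}, we obtain
\[
 \E^*\max_\sigma\Big|\sum_{\ba\in\mathcal A}F_s(\bz_\ba,I_\ba(\sigma,\Delta))\Big|
 \lesssim m^2\ell(\log\ell)^2+m^{3/2}\ell^6+m\ell^9
 \lesssim\ell^{21}(\log\ell)^2.
\]
We sum over the groups and add $\sum_\ba G(\bz_\ba)$, whose mean is
$\lesssim m^2\ell\log\ell$. Then we pick an array $\Delta$ for which the total is
at most its mean. Lemma~\ref{lem:FG} provides a net with these determinants.
By Lemmas~\ref{lem:cells}, \ref{lem:good} and~\ref{lem:causal}(ii), it
satisfies $D(\bm X)\lesssim\ell^{21}(\log\ell)^2$.
\end{proof}

\begin{remark}
The estimates of Section~\ref{sec:lattices} are needed only for the power
saving. Without any conditioning we have $|\mathcal E_s|\le q^2$. We also have
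$|\E\mathcal E_s|\lesssim1$, because the probability of $\bh\in C_s(\bz)^\perp$
depends only on the support of $\bh$. Step~4 then gives
$D(\bm X)\lesssim m^2+q^2m^{3/2}\sqrt{\log q}$. With $q$ of order $m^{1/5}$ this
already yields $D(n,3)\lesssim(\log n/\log\log n)^2$.
\end{remark}

\section{The discrepancy bound in higher dimensions}\label{sec:high}

For $d\ge4$ the determinants are no longer free. We use instead a variant of
the constructions in \cite{Fau82,Tez93} with varying interpolation nodes.
In this section $q$ is a sufficiently large prime and $m\ge q^{8d}$.

Fix disjoint sets $\Omega_1,\dots,\Omega_d\subseteq\F$ of size
$\lfloor q/d\rfloor$. For nodes $\omega_{i,j}\in\Omega_i$ let
$M_{i,a}(\xi)=\prod_{j\le a}(\xi-\omega_{i,j})$. Let $V$ be the space of
polynomials over $\F$ of degree less than $m$, and define the forms by the
Newton expansions
\[
 f=\sum_{j=1}^m\phi_{i,j}(f)\,M_{i,j-1}\qquad(i=1,\dots,d).
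\]
The forms $\phi_{i,j}$ with $j\le a$ vanish on $f$ if and only if $M_{i,a}$
divides $f$. Since polynomials $M_{i,a}$ with different $i$ are coprime, we
obtain a net. For $|\ba|=m-s$ we have
\begin{equation}\label{eq:GRS}
 C_\ba=\{(\mu_i\,g(\omega_{i,a_i+1}))_{i=1}^d:\deg g<s\},
 \qquad\mu_i\coloneqq\prod_{k\ne i}M_{k,a_k}(\omega_{i,a_i+1}).
\end{equation}
For $\su\subseteq\{1,\dots,d\}$ let $\mathcal W_{s,\su}$ be the set of pairs
$(\ba,\bh)$ with $|\ba|=m-s$, $\bh\in C_\ba^\perp$ and
$\operatorname{supp}\bh=\su$. For $\su\ne\emptyset$ this set is empty unless
$|\su|>s$. In that case each $\ba$ occurs with at most $q^{|\su|-s}$ vectors $\bh$.

\begin{lemma}\label{lem:nodes}
The nodes can be chosen with the following property. Let $1\le s<|\su|$ and
$\sv\subseteq\su$ with $1\le|\sv|\le d-2$. Then the number of
$(\ba,\bh)\in\mathcal W_{s,\su}$ with prescribed $(a_i,h_i)_{i\in\sv}$ is
$\lesssim m^{d-1-|\sv|}q^{|\su|-s-|\sv|}$.
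\end{lemma}

\begin{proof}
Draw the nodes independently and uniformly, and put $\nu=|\sv|$. Choose two
indices $k,k'\notin\sv$. Fix all $a_i$ with $i\ne k,k'$, and condition on the
nodes of all coordinates other than $k$. Then $j=a_k$ determines $\ba$. Let
$Z_j\le q^d$ be the number of admissible $\bh$ for this $\ba$. It is a function
of $\omega_{k,1},\dots,\omega_{k,j+1}$.

By \eqref{eq:GRS}, $\bh$ lies in $C_\ba^\perp$ if and only if $(\mu_ih_i)_i$ lies
in a subspace that depends only on the nodes $\omega_{i,a_i+1}$. This subspace
has at most $q^{|\su|-s}$ vectors with support $\su$. For $j\ge\nu$ condition on
$\omega_{k,j+1}$ and on $\omega_{k,1},\dots,\omega_{k,j-\nu}$. Up to known nonzero
factors, the $\mu_i$ with $i\in\sv$ are then the values of
$\prod_{l=j-\nu+1}^j(\xi-\omega_{k,l})$ at $\nu$ distinct points. These values
determine the monic polynomial. So $(\mu_i)_{i\in\sv}$ takes any given value
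with probability at most $\nu!/|\Omega_k|^\nu\lesssim q^{-\nu}$. It follows that
\[
 \E[Z_j\mid\omega_{k,1},\dots,\omega_{k,j-\nu}]\lesssim q^{|\su|-s-\nu}.
\]
We apply Azuma's inequality on each residue class of $j$ modulo $\nu+1$. Except
with probability $d\exp(-\sqrt m/2)$, we get
\[
 \sum_jZ_j\lesssim mq^{|\su|-s-\nu}+q^dm^{3/4}\lesssim mq^{|\su|-s-\nu}.
\]
There are $\lesssim(mq)^d$ such conditions, so all of them hold for some choice
of nodes. It remains to sum over the $d-2-\nu$ indices $a_i$ with
$i\notin\sv\cup\{k,k'\}$.
\end{proof}

We will choose the bijections $\pi_{i,j}$ at random. The following standard
symmetrization compares them with Gaussian vectors.

\begin{lemma}\label{lem:convex}
Let $A$ be a uniformly random subset of $\F$ of size $x$, let $\Gamma$ be a
standard Gaussian vector in $\mathbb R^{\F}$, and let $\Phi$ be convex. Then
$\E\Phi(\bm1_A-x/q)\le\E\Phi(\sqrt{2\pi}\,\Gamma)$.
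\end{lemma}

\begin{proof}
By Jensen's inequality we may replace $\bm1_A-x/q$ by $\bm1_A-\bm1_{A'}$, with an
independent copy $A'$. Match $A\setminus A'$ with $A'\setminus A$ at random.
Exchanging the two members of a matched pair preserves the distribution. So,
given the pairs, the vector has the form $U-U'$, where each of $U,U'$ consists
of independent signs on a subset of the coordinates. We have
$\Phi(U-U')\le\frac12\Phi(2U)+\frac12\Phi(-2U')$. Each of $U$ and $-U'$ is
distributed as the conditional expectation of $\sqrt{\pi/2}\,\Gamma$ given the
signs of $\Gamma$ on that subset. Apply Jensen's inequality again.
\end{proof}

We also need Lata\l a's moment bound. Let $T$ be a real $\kappa$-linear form on
Euclidean spaces and $\mathcal P$ a partition of its arguments. Let
$\|T\|_{\mathcal P}$ be the norm of the $|\mathcal P|$-linear form obtained by
merging the arguments in each block into one tensor with the Euclidean norm.
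This norm does not increase when $\mathcal P$ is refined, and for a single block
it is the Hilbert--Schmidt norm. By \cite[Theorem~1]{Lat06}, for $p\ge2$ and
independent standard Gaussian vectors $\Gamma_i$,
\begin{equation}\label{eq:latala}
 \|T(\Gamma_1,\dots,\Gamma_\kappa)\|_{L_p}
 \le C_\kappa\sum_{\mathcal P}p^{|\mathcal P|/2}\|T\|_{\mathcal P}.
\end{equation}

\begin{theorem}\label{thm:high}
For $d\ge4$ and $n\ge16$ we have
$D(n,d)\lesssim(\log n)^{d-1}(\log\log n)^{1-d/2}$.
\end{theorem}

\begin{proof}
Take the nodes from Lemma~\ref{lem:nodes} and draw the $\pi_{i,j}$ independently
and uniformly. Fix $s$ and arbitrary, unrelated arrays $\bm x$ and $\bm y$. The
cells $Y_\ba=\bm c_\ba+C_\ba$ are then deterministic, and the functions
$f_{i,j}=\bm1_{A_{i,j}}-x_{i,j}/q$ are independent.

Insert $\bm1_{A_{i,j}}=f_{i,j}+x_{i,j}/q$ into \eqref{eq:Ea} and expand. Let a tilde
denote the unitary Fourier transform on $\F$. Since $\tilde f_{i,j}(0)=0$, the
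character property gives
\[
 \sum_{|\ba|=m-s}E_\ba(\bm x,\bm y)=\sum_{|\su|>s}T_\su\big((f_{i,j})_j:i\in\su\big).
\]
Here, with $\kappa=|\su|\ge2$ and
$\theta_\ba=\prod_{i\notin\su}x_{i,a_i+1}/q\in[0,1]$,
\[
 T_\su(g_i:i\in\su)\coloneqq q^{s-\kappa/2}\!\!\sum_{(\ba,\bh)\in\mathcal W_{s,\su}}\!\!
 \theta_\ba\,\ee(\bh\cdot\bm c_\ba/q)\prod_{i\in\su}\tilde g_{i,a_i+1}(h_i).
\]
This is a real $\kappa$-linear form on $\mathbb R^{mq}$, because
$\mathcal W_{s,\su}$ is invariant under $\bh\mapsto-\bh$.

Split $\su$ into two nonempty parts $\sv,\sv'$ of size at most $d-2$. The
Cauchy--Schwarz inequality over $\mathcal W_{s,\su}$ and Lemma~\ref{lem:nodes} give
\[
 \|T_\su\|_{\{\sv,\sv'\}}\lesssim q^{s-\kappa/2}
 \big(m^{2d-2-\kappa}\,q^{2(\kappa-s)-\kappa}\big)^{1/2}=m^{d-1-\kappa/2}.
\]
Let $p=m\log q$. Every partition that refines such a split contributes
$\lesssim m^{d-1}(\log q)^{d/2}$ to \eqref{eq:latala}.

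The only other partitions are the single block and, for $\kappa=d$, those with
block sizes $1$ and $d-1$. For these we use the Hilbert--Schmidt norm. If
$\kappa<d$, then $T_\su$ has $(mq)^\kappa$ coefficients in the Fourier basis, each
of modulus at most $q^sm^{d-1-\kappa}$. So the norm is at most
$q^{2d}m^{d-1-\kappa/2}$. If $\kappa=d$, then there are at most $m^{d-1}q^d$ nonzero
coefficients, each of modulus at most $q^s$. So the norm is at most
$q^{2d}m^{(d-1)/2}$. Since $\kappa\ge2$ and $d\ge4$, the contribution to
\eqref{eq:latala} is in both cases at most $q^{2d}m^{d-3/2}\log q\le m^{d-1}$.

The function $|T_\su|^p$ is convex in each $f_{i,j}$ separately. We apply
Lemma~\ref{lem:convex} to one $f_{i,j}$ at a time, use \eqref{eq:latala}, and sum
over $\su$ and $s$. This gives
\[
 \Big\|\sum_{m-d<|\ba|<m}E_\ba(\bm x,\bm y)\Big\|_{L_p}\lesssim m^{d-1}(\log q)^{d/2}.
\]
There are $q^{2dm}=\exp(2dp)$ pairs $(\bm x,\bm y)$, so the expected maximum over
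all of them obeys the same bound. By Lemma~\ref{lem:cells}, some net satisfies
$D(\bm X)\lesssim m^{d-1}(\log q)^{d/2}$.

For large $n$ choose a prime $q$ between $(\log n)^{1/(10d)}$ and twice this
number, and put $m=\lceil\log n/\log q\rceil\ge q^{8d}$. The assertion follows
from Lemma~\ref{lem:alln}.
\end{proof}

For infinite sequences in $[0,1)^d$, the constructions in
\cite{Hal60,Sob67,Fau82,Nie92} give the order $(\log n)^d$. It can be improved
as well.

\begin{corollary}\label{cor:seq}
For every $d\ge2$ there is an infinite sequence in $[0,1)^d$ whose initial
segments $\bm X_n$, $n\ge16$, satisfy
\[
 D(\bm X_n)\lesssim\begin{cases}
 (\log n)^{21/11}(\log\log n)^2&\text{if }d=2,\\
 (\log n)^d(\log\log n)^{(1-d)/2}&\text{if }d\ge3.
 \end{cases}
\]
\end{corollary}

\begin{proof}
Let $n_k=2^{2^k}$. Take the nets constructed above for $n_k$ in dimension
$d+1$. Lemma~\ref{lem:alln} turns each into a block of $n_k$ points in
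$[0,1)^d$, all of whose initial segments satisfy the stated bound with $n_k$
in place of $n$. Concatenate the blocks. If the $n$-th point lies in block $k$,
then $\log n_k\lesssim\log n$. The quantity $D$ is subadditive under unions, and
the bounds for the blocks grow geometrically in $k$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that $n^{-1}(\log n)^{d-1}$ is not the optimal order of the star
discrepancy in any dimension $d\ge3$. The proofs are probabilistic and the
gain is asymptotic; we have not tried to make the constructions practical.

The true order of $D(n,d)$ remains open. The exponent $21/11$ reflects the
crude estimates in Section~\ref{sec:lattices} and lies above the conjectured
value $3/2$. We obtain a power saving only for $d=3$, where
Lemma~\ref{lem:FG} is available. It would be interesting to obtain one for
$d\ge4$, and to find explicit point sets that beat \eqref{eq:halton}.

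\end{document}
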